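\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
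\newcommand{\tS}{\widetilde{S}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\lto}{\longrightarrow}

\begin{document}

\title{Summation formulae for Braverman--Kazhdan spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Poisson summation formula for the affine closure of $[P,P]\backslash G$, where $P$ is any parabolic subgroup of any split simply connected semisimple group $G$ over a number field. It holds for all Schwartz functions. Each side is a sum over all rational points of a singular variety, and the term attached to a point vanishes when the test function vanishes near that point at one finite place. For the proof we write the constant terms of degenerate Eisenstein series as equivariant integrals over Slodowy varieties of the dual group. The main step is at the Archimedean places. There we use vanishing cycles on slices in the affine Grassmannian, together with a geometric model for the intertwining operators of split real groups.
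\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a split, semisimple, simply connected group over a number field $F$. Let $M$ be a Levi subgroup and let $\cP(M)$ be the set of parabolic subgroups with Levi factor $M$. For a parabolic subgroup $P$ let
\begin{equation}
X_P^\circ:=P^{\der}\backslash G,\qquad X_P:=\operatorname{Spec}F[X_P^\circ].
\end{equation}
The variety $X_P$ is called a \textbf{Braverman--Kazhdan space}. It is the disjoint union of the $X_{P'}^\circ$ for $P'\geq P$ \cite{VP}, and it is usually singular. When $P$ is maximal it is the cone of highest weight vectors in a fundamental representation; split quadrics are examples. When $P$ is a Borel subgroup it is the closure of the basic affine space. In this paper we prove a summation formula for every $X_P$.

\subsection{A summation formula}
For each place $v$ and each $P,Q\in\cP(M)$ there is a Fourier transform $\cF_{Q|P}$ from functions on $X_P^\circ(F_v)$ to functions on $X_Q^\circ(F_v)$. Following Braverman and Kazhdan \cite{BK99,BK02} we set
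\begin{equation}\label{S:def}
\cS(X_P(F_v)):=\sum_{R\in\cP(M)}\cF_{P|R}\,\cS(X_R^\circ(F_v)).
\end{equation}
Here $\cS(X_R^\circ(F_v))$ is the usual Schwartz space of a smooth variety, so it is $C_c^\infty(X_R^\circ(F_v))$ when $v$ is finite. The restricted tensor product of the spaces \eqref{S:def} is $\cS(X_P(\A_F))$. The details are in \S\ref{sec:Schwartz}.

A Schwartz function is defined only on $X_P^\circ$, and it is typically unbounded near the singular locus. Our main theorem gives it a value at every rational point.

\begin{thm}\label{thm:main}
There are linear forms $\ev_x:\cS(X_P(\A_F))\to\CC$, for $P\in\cP(M)$ and $x\in X_P(F)$, with the following properties.
\begin{enumerate}
\item If $x\in X_P^\circ(F)$ then $\ev_x(f)=f(x)$.
\item If $f=f_v\otimes f^v$ for a finite place $v$, and $f_v$ vanishes in a neighborhood of $x$ in $X_P(F_v)$, then $\ev_x(f)=0$.
\item For all $P,Q\in\cP(M)$ and all $f\in\cS(X_P(\A_F))$ one has
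\begin{equation}\label{PS}
\sum_{x\in X_P(F)}\ev_x(f)=\sum_{y\in X_Q(F)}\ev_y(\cF_{Q|P}f).
\end{equation}
Both sums converge absolutely.
\end{enumerate}
\end{thm}

For $G=\SL_2$ this is Poisson summation on the plane. In general it proves the Poisson summation conjecture for Braverman--Kazhdan spaces, with boundary terms that are local at the finite places.

Braverman and Kazhdan gave a summation formula for $X_P$ under restrictions on the test functions that remove the boundary terms \cite{BK02}. The formulae for general test functions that we know of concern maximal $P$. Getz and Liu treated the Lagrangian Grassmannian \cite{GL}. Choie and Getz treated all maximal $P$ subject to a conjecture on the poles of Eisenstein series \cite{CG}, and Hsu removed this hypothesis for classical groups and $G_2$ \cite{Hsu1}. In these works the boundary terms are residues of Eisenstein series. For quadrics in an even number of variables Getz expressed the boundary terms geometrically \cite{Getz}, and Hsu showed in the split case that they are determined by germs at the origin \cite{Hsu2}. The problem of understanding boundary terms on other spaces is discussed in \cite[\S 10]{Mod}. In types $E$ and $F$ even the local theory has been incomplete (see \cite{Hsu3}).

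Theorem \ref{thm:main} covers all types and all parabolic subgroups. It does not contain the theorem of \cite{Getz}, which allows nonsplit quadratic forms and expands the boundary term as a sum over smaller quadrics. We also do not prove the analogue of (2) at Archimedean places.

\subsection{Canonicity}
The contribution of each stratum to \eqref{PS} can be written without residues or regularization. For a parabolic subgroup $P'$ with Levi factor $M'\geq M$ and unipotent radical $N_{P'}$, let $r(P')$ be the semisimple rank of $M'$. For $R\in\cP(M)$ let
\begin{equation}\label{gate}
R_{P'}:=(R\cap M')N_{P'}\in\cP(M).
\end{equation}
For a finite place $v$ let $\cS^{v,R}\leq\cS(X_P(\A_F))$ be spanned by the functions $f_v\otimes f^v$ such that $\cF_{R|P}f_v\in C_c^\infty(X_R^\circ(F_v))$. For any one $v$, the spaces $\cS^{v,R}$ together span $\cS(X_P(\A_F))$.

\begin{thm}\label{thm:explicit}
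The forms $\ev_x$ that we construct satisfy, for $f\in\cS^{v,R}$ and $P'\geq P$,
\[
\sum_{x\in X_{P'}^\circ(F)}\ev_x(f)=\sum_{P\leq P''\leq P'}(-1)^{r(P')-r(P'')}\sum_{y\in X^\circ_{R_{P''}}(F)}\cF_{R_{P''}|P}f(y).
\]
For any family of forms as in Theorem \ref{thm:main}, the common value of the two sides of \eqref{PS} is $\sum_{y\in X_R^\circ(F)}\cF_{R|P}f(y)$. In particular this value is uniquely determined and $G(F)$-invariant.
\end{thm}

\subsection{Sketch of the proof of Theorem \ref{thm:main}}
We reduce to maximal $P$ by fibering $X_P^\circ$ over the spaces $X_{P'}^\circ$. For maximal $P$, an idele class character $\chi$, and $\chi_s:=\chi|\cdot|^s$, a Schwartz function $f$ has a Mellin transform $f_{\chi_s}$ in the degenerate principal series. Let $E(g,f_{\chi_s})$ be the associated Eisenstein series, and let $\Lambda$ be the multiset of pairs $(k,j)$ that describes the dual unipotent radical (see \S\ref{ssec:groups}).

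\begin{thm}\label{thm:poles}
Let $P$ be maximal and let $f\in\cS(X_P(\A_F))$ be $K$-finite. The order of the pole of $E(g,f_{\chi_s})$ at $s_0\in\CC$ is at most
\begin{equation}\label{m}
m(\chi,s_0):=\#\{(k,j)\in\Lambda:\ \chi_{s_0}^k=|\cdot|^{\pm(j+1)}\}.
\end{equation}
If $f\in\cS^{v,P}$ for some finite place $v$, then $E(g,f_{\chi_s})$ is holomorphic for $\re s\leq0$.
\end{thm}

The individual summands in the constant term of $E(g,f_{\chi_s})$ have many more poles than this. We show that the summands with a common exponent are the fixed point contributions to an equivariant integral over a Slodowy variety of the dual group, and this forces the extra poles to cancel. For everywhere unramified data the idea is due to Kazhdan and Okounkov \cite{KO}; the poles in that case are also studied by Hegde \cite{Hegde}.

To treat all test functions we prove that \emph{every} local section contributes a cohomology class to the integrand (Theorem \ref{thm:local}). At finite places this follows from conditions in codimension one, by methods familiar from the geometry of Hecke algebras \cite{ChG}. At Archimedean places the intertwining operators have too many poles for that argument. There we interpret their matrix coefficients as intersection numbers, and we use vanishing cycles to confine the intersections to the centralizer of a nilpotent element. For complex groups the interpretation is due to Braverman and Finkelberg \cite{BF}; see also \cite{GR}, and \cite{Dr} for related ideas in type $A$. For real groups we have not found such an interpretation in the literature, and we construct one.

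We fix notation in \S\ref{sec:prelim} and introduce the Slodowy varieties in \S\ref{sec:Slodowy}. Theorem \ref{thm:local} is proved in \S\ref{sec:na} and \S\ref{sec:arch}. We use it in \S\ref{sec:Schwartz} to set up the Schwartz spaces and in \S\ref{sec:poles} to prove Theorem \ref{thm:poles}. Theorems \ref{thm:main} and \ref{thm:explicit} are deduced in \S\ref{sec:proof}. In \S\ref{sec:app} we count points on the cones $X_P$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Groups}\label{ssec:groups}
Fix a pinning of $G$ with maximal torus $T\leq M$ and Borel subgroup $B=TU$. It determines representatives $\dot w$ of the elements of the Weyl group $W$ and a maximal compact subgroup $K=\prod_vK_v$. Let $\hG$ be the complex dual group. Gothic letters always denote Lie algebras on the dual side; thus $\fg=\operatorname{Lie}\hG$ and $\ft=\operatorname{Lie}\hT=X^*(T)\otimes\CC$.

Let $\Phi\supset\Phi^+$ be the coroots and positive coroots of $G$, viewed as roots of $\hG$, with root vectors $e_\alpha$. Put $I(w):=\{\alpha>0:w\alpha<0\}$. For $\lambda\in\ft$ and a quasi-character $\nu$ of $T$ we write $\lambda_\alpha:=\langle\lambda,\alpha\rangle$ and $\nu_\alpha:=\nu\circ\alpha$.

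Let $A:=M/M^{\der}$. Let $\Sigma$ be the set of indivisible elements among the nonzero images of $\Phi$ in $X_*(A)$, and let $\Sigma_P\subset\Sigma$ be the subset coming from $N_P$. The \textbf{chamber} of $P$ is the set of $\sigma\in X^*(A)\otimes\RR$ that are nonnegative on $\Sigma_P$.

Let $\beta\in\Sigma$ and $k\geq1$. The span of the $e_\alpha$ with $\alpha\mapsto k\beta$ is a representation of a principal $\mathfrak{sl}_2$ in $\fm$. Let $\Lambda_\beta=\Lambda_{-\beta}$ be the multiset containing one pair $(k,j)$ for each irreducible summand of dimension $2j+1$. For a quasi-character $\chi$ of $A$, local or global, set
\begin{equation}
d_\beta(\chi):=\prod_{(k,j)\in\Lambda_\beta}L(1+j,\chi_\beta^k),\qquad d_P(\chi):=\prod_{\beta\in\Sigma_P}d_\beta(\chi).
\end{equation}
Global $L$-functions are completed. We use the standard character $\psi$ of $F\backslash\A_F$ and self-dual measures on root groups.

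\subsection{Intertwining operators}
Fix a place $v$. Let $I_B(\nu)$ and $I_P(\chi)$ denote normalized induction. Define $N_w(\nu):I_B(\nu)\to I_B(w\nu)$ by
\[
N_w(\nu)f(g):=\prod_{\alpha\in I(w)}\frac{\varepsilon(0,\nu_\alpha,\psi)L(1,\nu_\alpha)}{L(0,\nu_\alpha)}\int_{(U\cap wUw^{-1})\backslash U}f(\dot w^{-1}ug)\,du.
\]
We use the following standard facts, which reduce to $\SL_2$ (see \cite{BK99,Sh}).
\begin{enumerate}
\item[(N1)] $N_{w'w}(\nu)=N_{w'}(w\nu)N_w(\nu)$ for all $w,w'\in W$.
\item[(N2)] If $v$ is finite, $N_w(\nu)$ is holomorphic apart from simple poles along the divisors $\nu_\alpha=|\cdot|^{-1}$ with $\alpha\in I(w)$.
\item[(N3)] $N_{ws_\alpha}(\nu)=N_w(\nu)$ on the divisor $\nu_\alpha=1$, for every $\alpha\in\Phi$.
\end{enumerate}

Choose $\psi_\beta\in\{\psi,\overline\psi\}$ with $\psi_{-\beta}=\overline\psi_\beta$. Define $\cF_{Q|P}(\chi):I_P(\chi)\to I_Q(\chi)$ by
\begin{equation}\label{F:def}
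\cF_{Q|P}(\chi)f(g):=\prod_{\beta\in\Sigma_P-\Sigma_Q}\ \prod_{(k,j)\in\Lambda_\beta}\gamma(-j,\chi_\beta^k,\psi_\beta)\int_{(N_P\cap N_Q)\backslash N_Q}f(ug)\,du,
\end{equation}
where $\gamma$ is Tate's factor. Up to the choice of additive characters this is the normalization of \cite{BK02}. One has
\begin{equation}\label{F:cocycle}
\cF_{R|Q}(\chi)\cF_{Q|P}(\chi)=\cF_{R|P}(\chi).
\end{equation}
This is clear when $Q$ lies on a minimal gallery from $P$ to $R$, so it suffices to treat $R=P$ with $Q$ adjacent. In that case the two integrals compose to $\prod_\alpha\gamma(0,\nu_\alpha,\psi)^{-1}\gamma(0,\nu_\alpha^{-1},\overline\psi)^{-1}$, where $\nu=\chi\delta_{B\cap M}^{-1/2}$ and $\alpha$ runs over the coroots that are crossed. The product telescopes along each $\mathfrak{sl}_2$-string because $\gamma(z,\eta,\psi)\gamma(1-z,\eta^{-1},\overline\psi)=1$.

\subsection{Equivariant cohomology}
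Cohomology has complex coefficients. We write $H^*_{H,Z}(Y,\cK)$ for $H$-equivariant cohomology with supports in $Z$, and $D$ for Verdier duality. For a representation $E$ of a torus, $\eu(E)$ is the product of its weights and $\eu'(E)$ is the product of its nonzero weights.

\section{Slodowy varieties}\label{sec:Slodowy}

Until \S\ref{sec:Schwartz} we assume that $P\geq B$ is maximal, and we let $Q$ be its opposite. We identify $A$ with $\mathbb{G}_m$ by the fundamental weight $\omega$, and we write $\Lambda:=\Lambda_\beta$ and $\fg=\fn^-\oplus\fm\oplus\fn$. Let $\chi$ be a unitary character of $F_v^\times$ or of $F^\times\backslash\A_F^\times$; we call these the local and global cases. Then $I_P(\chi_s)\leq I_B(\nu_s)$, where $\nu_s:=\chi_s\delta_{B\cap M}^{-1/2}$. Explicitly,
\[
(\nu_s)_\alpha=\chi_s^{k(\alpha)}|\cdot|^{i(\alpha)},\qquad k(\alpha):=\langle\omega,\alpha\rangle,\quad i(\alpha):=-\langle\rho_M,\alpha\rangle.
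\]

Let $e$ be the sum of the $e_{-\alpha}$ over the simple roots $\alpha$ of $\fm$, and complete it to an $\mathfrak{sl}_2$-triple $(e,-2\rho_M,e')$. Thus $\ad e$ raises $i$ by one. Let $\fb_w$ (resp.\ $\fb_w^+$) be the Borel subalgebra whose roots are the $\alpha$ with $w\alpha<0$ (resp.\ $w\alpha>0$). Set
\[
W^M:=\{w\in W:e\in\fb_w\}.
\]
This is the usual set of minimal coset representatives. Let $w_M$ be the longest element of the Weyl group of $M$. Then $\fb^+:=\fb^+_{w_M}$ contains both $e$ and $\fn$.

\subsection{Classes}
Fix $s_0\in\CC$ and $w_1\in W^M$, and put $z:=s-s_0$. For $n\in\ZZ$ let
\[
\Phi_n:=\{\alpha\in\Phi:(\nu_{s_0})_\alpha=|\cdot|^n\}.
\]
Let $L_0\leq\hG$ be the connected reductive subgroup with maximal torus $\hT$ and roots $\Phi_0$. Let $\fg_0$ be its Lie algebra and $W_0$ its Weyl group. It acts on $\fg_1:=\bigoplus_{\alpha\in\Phi_1}\CC e_\alpha$, and $e\in\fg_1$. Let $\cB$ be the $L_0$-orbit of $\fb_{w_1}$, which is a flag variety of $L_0$. Define
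\begin{gather*}
\cX:=\{(\fb,x)\in\cB\times\fg_1:x\in\fb\},\qquad S:=e+(\fg_1\cap\ker\ad e'),\\
\tS:=\cX\times_{\fg_1}S,\qquad \cB_e:=\{\fb\in\cB:e\in\fb\},\qquad\Omega:=w_1W_0\cap W^M.
\end{gather*}
The map $\tS\to S$ is proper, and its fiber over $e$ is $\cB_e$. The torus $A^\vee:=\omega(\CC^\times)\leq\hT$ acts on all of these varieties. We identify $H^*_{A^\vee}(\mathrm{pt})$ with $\CC[z]$.

\begin{lem}\label{lem:S}
One has $\dim S=m(\chi,s_0)$. The space $S-e$ lies in $\fn$ if $\re s_0\geq0$ and in $\fn^-$ if $\re s_0\leq0$. The variety $\tS$ is smooth, its $A^\vee$-fixed points are the $(\fb_w,e)$ with $w\in\Omega$, and $H^*_{A^\vee}(\tS)=H^*_{A^\vee}(\cB_e)$.
\end{lem}

\begin{proof}
The kernel of $\ad e'$ is spanned by lowest weight vectors. On the one in $\fn$ (resp.\ $\fn^-$) attached to $(k,j)$, the quasi-character $\nu_{s_0}$ takes the value $\chi_{s_0}^{k}|\cdot|^{-j}$ (resp.\ $\chi_{s_0}^{-k}|\cdot|^{-j}$). Those in $\fm$ do not lie in $\fg_1$. This gives the first two assertions, and shows that $A^\vee$ contracts $S$ to $e$. The last assertion follows.

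Since $\fg_1=[\fg_0,e]\oplus T_eS$, the slice $S$ is transversal to the $L_0$-orbits at $e$, and hence everywhere. Thus $\tS$ is smooth. No element of $\Phi_0$ is a root of $\fm$, so $A^\vee$ and $\hT$ have the same fixed points on $\cB$.
\end{proof}

We say that a family $(c_w)_{w\in\Omega}$ of Laurent series in $z$ is a \textbf{class} if it is the restriction to the fixed points of an element of $H^*_{A^\vee}(\tS)\otimes_{\CC[z]}\CC[[z]]$. It is a \textbf{compact class} if this element can be chosen with supports in $\cB_e$. Classes form a ring in which the compact classes are an ideal. Pushing forward to $S$ and applying the localization formula, we obtain
\begin{equation}\label{loc}
\sum_{w\in\Omega}\frac{c_w}{\eu(T_w\tS)}\in\begin{cases}z^{-m(\chi,s_0)}\CC[[z]]&\text{for a class,}\\ \CC[[z]]&\text{for a compact class.}\end{cases}
\end{equation}
If $h$ is a power series on $\ft$ then $(h(z\,w\omega))_w$ is a class, being a power series in Chern classes of line bundles on $\cB$. We call such classes \textbf{tautological}.

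If $\chi$ is global, the variety $\tS$ for $\chi$ is a closed subvariety of the one for $\chi_v$. Hence classes and compact classes for $\chi_v$ restrict to classes and compact classes for $\chi$.

The following is the local theorem on which the paper rests.

\begin{thm}\label{thm:local}
In the local case let $f_s$ be a $K_v$-finite section of $I_P(\chi_s)$ that is holomorphic near $s_0$, and let $g\in G(F_v)$. Then
\begin{equation}\label{phi}
\varphi_w:=d_P(\chi_s)^{-1}N_w(\nu_s)f_s(g),\qquad w\in\Omega,
\end{equation}
is a class. If $v$ is finite and $\re s_0<0$, it is a compact class.
\end{thm}

We record the first step of the proof, which is the same at all places. The operator $N_{w_M}(w_M\nu_s)$ is induced from the long intertwining operator of $M$ at $\rho_M$. In the compact picture it is therefore a nonzero constant times the projection onto $I_P(\chi_s)$. So there is a holomorphic $K_v$-finite section $f'$ of $I_B(w_M\nu)$, defined for \emph{all} $\nu$ near $\nu_{s_0}$, such that
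\begin{equation}\label{lift}
N_w(\nu_s)f_s=N_{ww_M}(w_M\nu)f'\big|_{\nu=\nu_s}\qquad(w\in W^M).
\end{equation}

\subsection{The global factor}
In the global case put $\Xi(\eta):=L(1,\eta)$ and
\begin{equation}\label{aw}
a_w(s):=d_P(\chi_s)\prod_{\alpha\in I(w)}\frac{\Xi((\nu_s)_\alpha^{-1})}{\Xi((\nu_s)_\alpha)}\qquad(w\in W^M).
\end{equation}
The function $\Xi$ has simple poles at $\eta=1$ and $\eta=|\cdot|^{-1}$, and no others. It satisfies
\begin{equation}\label{FE}
\Xi(\eta^{-1})=\varepsilon(0,\eta)^{-1}\,\Xi(\eta|\cdot|^{-1}).
\end{equation}

\begin{lem}\label{lem:tele}
After \eqref{FE} is applied to the numerators in \eqref{aw}, all the denominators cancel.
\end{lem}

\begin{proof}
Fix $k$. Let $n_i$ be the number of $\alpha$ with $(k(\alpha),i(\alpha))=(k,i)$, and let $m_i$ be the number of these that lie in $I(w)$. The exponent of $\Xi(\chi_s^k|\cdot|^i)$ is $m_{i+1}-m_i$ for $i<0$, and $(n_i-m_i)-(n_{i+1}-m_{i+1})$ for $i\geq0$. The roots in $I(w)$ span $\fn\cap\fb_w$, which is stable under $\ad e$. The map $\ad e$ is injective in degrees $i<0$ and surjective from degrees $i\geq0$. Hence the exponents are nonnegative.
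\end{proof}

\begin{prop}\label{prop:global}
The family $(a_w(s)\,\eu(T_w\tS))_{w\in\Omega}$ is a class.
\end{prop}

\begin{proof}
Assume first that $\Xi$ does not vanish at any $(\nu_{s_0})_\alpha$. For $\nu=\nu_{s_0}|\cdot|^\lambda$, the poles of $\prod_{w\alpha>0}\Xi(\nu_\alpha)$ near $\lambda=0$ come from the $\alpha\in\Phi_0\cup\Phi_{-1}$ with $w\alpha>0$. Up to sign these are the weights of $T_w\cX$. Hence
\[
\prod_{w\alpha>0}\Xi(\nu_\alpha)=\frac{h(w\lambda)}{\eu(T_w\cX)}\qquad(w\in w_1W_0)
\]
for a power series $h$ independent of $w$. For $w\in\Omega$ the factors with $\alpha$ a root of $\fm$ do not depend on $w$. Removing them and putting $\lambda=z\omega$, we find
\[
a_w(s)=\frac{C\,h(z\,w\omega)}{J(s)\,\eu'(T_w\cX)},\qquad J(s):=d_P(\chi_s)^{-1}\prod_{k(\alpha)>0}\Xi((\nu_s)_\alpha),
\]
with $C$ a constant.

The factors of $J$ are indexed by a basis of $\fn/(\fn\cap\ker\ad e)$. Those with a pole at $s_0$ come from $\Phi_0$ or $\Phi_{-1}$. The first kind number $\dim([\fg_0,e]\cap\fn)$. By duality the second kind number $\dim([\fg_0,e]\cap\fn^-)$. So $J(s)\,\eu'([\fg_0,e])$ is a unit in $\CC[[z]]$. Since $\eu'(T_w\cX)=\eu(T_w\tS)\,\eu'([\fg_0,e])$, our family is a unit times a tautological class.

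This argument and Lemma \ref{lem:tele} involve only the germs of $\Xi$ at finitely many points, their poles, and \eqref{FE}. Choose holomorphic germs $\Xi'$ at these points that satisfy \eqref{FE} and do not vanish. This is possible also at the fixed points of $\eta\mapsto\eta^{-1}|\cdot|^{-1}$, because a character of order at most two has root number $1$. For all but finitely many $c\in\CC$, the case already treated applies to $\Xi+c\,\Xi'$. By Lemma \ref{lem:tele} the resulting family is a polynomial in $c$. Its coefficients are therefore classes, and we may set $c=0$.
\end{proof}

\section{Non-Archimedean intertwining operators}\label{sec:na}

\begin{proof}[Proof of Theorem \ref{thm:local} for finite $v$]
Let $E:=\fg_1\cap\fb^+$, and let $Z\subset\cX$ be the preimage of $E$. With $f'$ as in \eqref{lift} and $\nu=\nu_{s_0}|\cdot|^\lambda$, put
\[
c_w(\lambda):=\eu(\fg_1/E)\,N_{ww_M}(w_M\nu)f'(g)\qquad(w\in w_1W_0).
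\]
By (N2), the second factor has at most simple poles near $\lambda=0$. They lie along the hyperplanes $\lambda_\alpha=0$ with $\alpha\in\Phi_1$, $e_\alpha\notin E$ and $e_\alpha\notin\fb_w$. With (N3) this gives:
\begin{enumerate}
\item each $c_w$ is holomorphic;
\item $\lambda_\alpha$ divides $c_w$ if $\alpha\in\Phi_1$, $e_\alpha\notin E$ and $e_\alpha\in\fb_w$;
\item $\lambda_\alpha$ divides $c_w-c_{ws_\alpha}$ if $\alpha\in\Phi_0$.
\end{enumerate}

We claim that $(c_w)$ is the restriction to the fixed points of an element $c$ of $H^*_{\hT,Z}(\cX)\otimes\CC[[\ft]]$. The Borel subgroup of $L_0$ with Lie algebra $\fg_0\cap\fb^+$ preserves $E$, so $Z$ is a vector bundle over each of its orbits on $\cB$. Thus $Z$ is paved by affine spaces. The module in question is the equivariant Borel--Moore homology of $Z$, so it is free, and membership can be tested at primes of height one.

By the localization theorem, at a prime other than the $(\lambda_\alpha)$ the condition is (1). At the prime $(\lambda_\alpha)$ we may replace $\cX$ and $Z$ by their fixed loci under $(\ker\alpha)^\circ$. For $\alpha\in\Phi_0$ both loci consist of the projective lines joining $w$ and $ws_\alpha$, and the condition is (3). For $\alpha\in\Phi_1$ the locus in $\cX$ consists of isolated points and of a line $\CC e_\alpha$ over each $w$ with $e_\alpha\in\fb_w$. This line lies in $Z$ if $e_\alpha\in E$, and otherwise meets $Z$ only at the origin. The condition is then (2). For the remaining $\alpha$ the locus is finite. This proves the claim.

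Now restrict to $A^\vee$ and regard $c$ as a Borel--Moore class on $Z$. Its refined Gysin pullback along $S\cap E\hookrightarrow E$ is a Borel--Moore class on $Z\cap\tS$. Since $\tS$ is smooth, this is a cohomology class $c'$ on $\tS$ with supports over $S\cap E$. The excess intersection formula gives
\[
c|_{\tS}=\eu\big(\fg_1/(E+T_eS)\big)\,c'.
\]
Here $\fg_1/E=\fg_1\cap\fn^-$ has no zero weight. By \eqref{lift}, it follows that
\[
c'_w=\eu(T_eS\cap\fn^-)\,N_w(\nu_s)f_s(g)\qquad(w\in\Omega).
\]
The dimension of $T_eS\cap\fn^-$ is the number of $(k,j)$ with $\chi_{s_0}^k|\cdot|^{1+j}=1$. This is the order of the pole of $d_P(\chi_s)$ at $s_0$. So $(\varphi_w)$ is a unit times $(c'_w)$. If $\re s_0<0$ then $S\cap E=\{e\}$ by Lemma \ref{lem:S}, and the class is compact.
\end{proof}

\section{Archimedean intertwining operators}\label{sec:arch}

In this section $v$ is Archimedean.

\subsection{$K_v$-types}
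A quasi-character $\nu$ of $T(F_v)$ has the form
\[
\nu_\alpha(x)=(x/\|x\|)^{-\epsilon_\alpha}|x|_v^{\lambda_\alpha},\qquad\epsilon\in X^*(T),\ \lambda\in\ft,
\]
where $\|\cdot\|$ is the ordinary absolute value. For real $v$ only the class of $\epsilon$ modulo $2$ matters. Let $V=\bigoplus_\gamma V_\gamma$ be an irreducible algebraic representation of $G$. Put $V^\epsilon:=V_\epsilon$ if $v$ is complex, and $V^\epsilon:=\bigoplus_{\gamma\equiv\epsilon\bmod2}V_\gamma$ if $v$ is real. As $V$ varies, the functions
\begin{equation}\label{Ktype}
bk\longmapsto(\nu\delta_B^{1/2})(b)\,\langle u,k^{-1}\xi\rangle,\qquad\xi\in V^\epsilon,\ u\in V^*,
\end{equation}
span the $K_v$-finite vectors of $I_B(\nu)$.

The operator $N_w(\nu)$ acts on $\xi$ through a map $V^\epsilon\to V^{w\epsilon}$ that is rational in $\lambda$. For simple $\alpha$ the classical computation for $\SL_2$ gives
\begin{equation}\label{rank1}
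N_{s_\alpha}(\nu)=\kappa\,\dot s_\alpha\prod_j\frac{\lambda_\alpha-j}{\lambda_\alpha+j}.
\end{equation}
For complex $v$ this holds on each $\SL_2$-submodule of dimension $n+1$, with $j=|\epsilon_\alpha|/2+1,\dots,n/2$. For real $v$ it holds on the subspace where $\mathrm{SO}_2$ has weight $\pm n$, with $0<j<n$ and $j\not\equiv n\bmod2$. The constant $\kappa$ has modulus one. It depends only on the restriction of $\nu_\alpha$ to the unit circle of $F_v$, and it is $1$ if that restriction is trivial.

\subsection{A geometric model}
Let $\Gr:=\hG((t))/\hG[[t]]$, and let $\hG_1$ be the kernel of $\hG[t^{-1}]\to\hG$. Let $\IC_V$ be the perverse sheaf attached to $V$ by the geometric Satake equivalence \cite{MV}, and let $\Gr_V$ be its support. We normalize the equivalence so that $V_\gamma$ is the cohomology of $\IC_V$ with supports in $\widehat U((t))t^\gamma$. Hyperbolic restriction \cite{Br} to a Levi subgroup of $\hG$ corresponds to restriction of representations.

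We define a variety $Y=Y^\epsilon$ with a map $q:Y\to\Gr_V$. If $v$ is complex, $Y:=\hG_1t^\epsilon\cap\Gr_V$ and $q$ is the inclusion. If $v$ is real, put $\tau:=\epsilon(-1)\in\hT$ and
\begin{equation}\label{Y}
\pi(g):=\tau g(-t)g(t)^{-1},\qquad Y^\infty:=\{g\in\hG((t)):\pi(g)\in\hG_1\}/\hG[[t^2]].
\end{equation}
Let $q:Y^\infty\to\Gr$ be the natural map and let $Y:=q^{-1}(\Gr_V)$. Write $\sigma$ for $t\mapsto-t$ followed by the action of $\tau$. Then $(\pi,q)$ identifies $Y$ with a union of connected components of
\[
\{(n,x)\in\hG_1\times\Gr_V:\ \sigma(n)=n^{-1},\ \sigma(x)=nx\}.
\]
So $Y$ is of finite type and $\pi|_Y$ is proper.

In both cases $Y$ is cut out of a formally smooth space on which $\hG_1$ acts compatibly with $q$. The orbits of $\hG_1$ on $\Gr$ are transversal to those of $\hG[[t]]$, so the action map $\hG[[t]]\times Y\to\Gr_V$ is smooth (after passing to a finite-dimensional quotient of $\hG[[t]]$). Consequently the preimages of the $\hG[[t]]$-orbits form a Whitney stratification of $Y$, and $q^*$ commutes with hyperbolic restriction up to a shift. Put $\cK:=q^*\IC_V$.

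The torus $\TT:=\hT\times\CC^\times$ acts on $Y$, the second factor by loop rotation. We specialize the equivariant parameters so that $e_\alpha t^{-m}$ has weight
\[
\lambda_\alpha+m\quad(v\text{ real}),\qquad\lambda_\alpha+\epsilon_\alpha/2+m\quad(v\text{ complex}).
\]
Then $\TT$-equivariant cohomology becomes a module over $\cR:=\CC[\ft]$. The $\hT$-fixed points of $Y$ are the $t^\gamma$ with $0\neq V_\gamma\leq V^\epsilon$.

For a Borel subalgebra $\fb\supset\ft$ let $Y_\fb$ be the attracting set of a cocharacter that is positive on the roots of $\fb$. It is closed. Define
\[
H_w:=H^*_{\TT,Y_{\fb_w^+}}(Y,\cK),\qquad H'_w:=H^*_{\TT,Y_{\fb_w}}(Y,D\cK).
\]
These modules are filtered by the hyperbolic restrictions at the fixed points. For $H_1$ the graded pieces are the $V_\gamma\otimes\cR$. Thus they are free, and by Braden's theorem \cite{Br} the intersection pairing $H_w\times H'_w\to\cR$ is perfect. By localization all the $H_w$ are lattices in a single vector space over the fraction field of $\cR$.

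A lift of $w$ to $\hG$ carries $Y^\epsilon$ to $Y^{w\epsilon}$, the module $H_w$ to $H_1$, and $\lambda$ to $w\lambda$. Hence any maps $\iota^\epsilon:V^\epsilon\otimes\cR\to H_1$ determine maps $\iota_w:=w^{-1}\circ\iota^{w\epsilon}:V^{w\epsilon}\otimes\cR\to H_w$.

\begin{prop}\label{prop:model}
There are isomorphisms $\iota^\epsilon$ and constants $\kappa_w\in\CC^\times$ such that
\begin{equation}\label{model}
\iota_w\circ N_w(\nu)=\kappa_w\,\iota_1 .
\end{equation}
One has $\kappa_{ws_\alpha}=\kappa_w$ whenever $\nu_\alpha$ is trivial on the unit circle.
\end{prop}

\begin{proof}
By (N1) it suffices to prove \eqref{model} for simple reflections, with $\kappa_{s_\alpha}=1$ when $\nu_\alpha$ is trivial on the unit circle. Indeed the constants then form a cocycle, and the last assertion follows by conjugating $\alpha$ to a simple root.

Suppose that $v$ is complex. Then $H_1=V_\epsilon\otimes\cR$. The operators \eqref{rank1} are those of the dynamical Weyl group, and \eqref{model} is the main theorem of \cite{BF}. (In rank one the attracting and repelling sets are affine spaces with weights $\pm\lambda_\alpha+j$, and \eqref{rank1} comes from the ratio of their Euler classes.) From now on suppose that $v$ is real.

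\emph{Step 1: definition of $\iota$.} Let $V^\theta$ be the twist of $V$ by the Cartan involution. By \eqref{Ktype} we may identify $V^\epsilon$ with $(I_B(\nu)\otimes V^\theta)^{K_v}$. So the center of the enveloping algebra acts on $V^\epsilon\otimes\cR$ and commutes with the $N_w$. The weight filtration of $V$ shows that this action is triangular: it sends $V_\gamma$ into the sum of $V_\gamma$ and lower weight spaces, and its diagonal part is the infinitesimal character $\lambda-\gamma$.

Over the fraction field, each $x\in V_\gamma$ is therefore the leading term of a unique eigenvector $\xi(x)$. It is also the leading term of a unique element $[x]$ of $H_1\otimes\operatorname{Frac}\cR$ concentrated at $t^\gamma$. Let $\rho^\vee$ be half the sum of $\Phi^+$, and set
\[
\iota^\epsilon(\xi(x)):=e^{-\pi i\langle\gamma,\rho^\vee\rangle/2}\,[x].
\]

\emph{Step 2: reduction to rank one.} Let $\alpha$ be simple, and group the weights $\gamma$ into strings for the corresponding $\SL_2\leq G$. Both $V^\epsilon\otimes\cR$ and $H_1$ have filtrations indexed by these strings. The graded pieces are the corresponding modules for the Levi subgroup of semisimple rank one; for $H_1$ this is hyperbolic restriction in stages. The maps $\iota$, the operator $N_{s_\alpha}$, and the comparison of $H_1$ with $H_{s_\alpha}$ induce their rank one analogues on the graded pieces. An eigenvector is determined by its leading term. So \eqref{model} follows from the case of $\SL_2$, provided that the constant there depends only on the parity of the highest weight.

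It remains to see that $\iota^\epsilon$ identifies the two lattices. Both are free, so it suffices to check this at primes of height one. Consider first a prime that is not of the form $(\lambda_\alpha-c)$ with $\alpha\in\Phi$. There the infinitesimal characters $\lambda-\gamma$ are distinct, so $V^\epsilon\otimes\cR$ is spanned by the $\xi(x)$. By the localization theorem $H_1$ is spanned by the $[x]$. Next consider $(\lambda_\alpha-c)$ with $\alpha$ simple. For the same reasons the filtrations by strings split, and we are reduced to $\SL_2$. Finally, if $\alpha>0$ is not simple, choose $w$ with $w\alpha$ simple. At the prime $(\lambda_\alpha-c)$ the operator $N_w$ is invertible and $H_w=H_1$. So \eqref{model} reduces this case to the previous one.

\emph{Step 3: the group $\SL_2$.} Let $V$ be the space of binary forms of degree $n$ in variables $x,y$. The Mirkovi\'c--Vilonen cycles correspond to the monomials $v_l:=x^{n-p}y^p$, where $l=n-2p$ (see \cite{BKK}; this fixes the pinning in the Satake equivalence).

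Let $\mathsf{e},\mathsf{h},\mathsf{f}$ be the standard basis of $\mathfrak{sl}_2$. On $K_v$-invariant vectors the Casimir element $(\mathsf h-1)^2+4\mathsf{ef}$ acts as $(\mathsf h-1)^2+4\mathsf e^2$. So it sends $v_l$ to $(\lambda-l)^2v_l+4(y\partial_x)^2v_l$, and
\[
\xi_l:=\xi(v_l)=\sum_{a\geq0}\frac{(y\partial_x)^{2a}v_l}{\prod_{b=1}^a(-2b)(\lambda-l+2b)}.
\]
By \eqref{Y}, the attracting cell of $t^l$ in $Y$ consists of the elements $\exp(\sum_{m\in I_l}b_me_\alpha t^{-m})\,t^l$, where
\[
I_l:=\{-l<m\leq p:\ m\equiv l\bmod2\}\cup\{0<m\leq p:\ m\not\equiv l\bmod2\}.
\]
Put $D_l(\lambda):=\prod_{m\in I_l}(\lambda+m)$. In rank one $\IC_V$ is a shifted constant sheaf, so $H_1$ is the Borel--Moore homology of the attracting set. Equivariant integration is a linear form $\int$ on it, and $\int[v_l]=D_l^{-1}$.

On the other hand, Gauss's theorem and the duplication formula give
\[
\xi_l(1,i)=i^p\,{}_2F_1\Big(\frac{p-n}2,\frac{p-n+1}2;\frac{\lambda-l}2+1;1\Big)=i^p\,\frac{D_{-n}(\lambda)}{D_l(\lambda)}.
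\]
After multiplying $\iota$ by a constant we have $\iota(\xi_l)=i^p[v_l]$. Therefore
\begin{equation}\label{gauss}
\xi(1,i)=D_{-n}(\lambda)\int\iota(\xi)\qquad\text{for all }\xi.
\end{equation}

Evaluation at $(1,i)$ has weight $\pm n$ under $\mathrm{SO}_2$. By \eqref{rank1},
\[
(N_{s_\alpha}\xi)(1,i)=\kappa'\,\frac{D_{-n}(-\lambda)}{D_{-n}(\lambda)}\,\xi(1,i),\qquad\kappa':=\kappa\,(\pm i)^n(-1)^{\lfloor n/2\rfloor}.
\]
The constant $\kappa'$ depends only on the parity of $n$, and it is $1$ for even $n$. By \eqref{gauss} we have $\int\iota_{s_\alpha}N_{s_\alpha}\xi_l=\kappa'\int\iota_1\xi_l$. Both integrands are concentrated at $t^l$, so \eqref{model} follows.

We now compare the lattices at a point $\lambda=c$. Both split according to $l$ modulo $4$; for $Y$ this is the decomposition given by the components of $\hG((t^2))/\hG[[t^2]]$. Both are stable under the operator with eigenvalues $(\lambda-l)^2$, which on $H_1$ comes from the Chern class of the determinant line bundle. So they split further into eigenlines, except for pairs $l>l'$ with $l\equiv l'\bmod4$ and $l+l'=2c$.

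For such a pair, each lattice has a basis of the form $\xi_{l'}$, $\xi_l+C(\lambda-c)^{-1}\xi_{l'}$ with $C\in\CC$. At $c$ the polynomial $D_l$ has a simple zero and $D_{l'}$ does not vanish. So there is only one $C$ for which $\int$ is regular on the lattice. Since $c\equiv n\bmod2$, the form $\int$ is regular on $V\otimes\cR$ by \eqref{gauss}. It is regular on $H_1$ because $\pi$ maps the attracting set properly to a vector space with weights $\lambda+m$, $m\not\equiv n\bmod2$. Hence the lattices agree.
\end{proof}

\subsection{Vanishing cycles}
We now take $\epsilon\in\ZZ\omega$, as we may for the quasi-characters $\nu_s$. Let $\bS\leq\TT$ be the two-dimensional subtorus fixing $e_\alpha t^{-1}$ for each simple root $\alpha$ of $\fm$. It contains $A^\vee$. Restricting equivariant cohomology to $\bS$ amounts to putting $\nu=\nu_s$.

Write elements of $\hG_1$ as $n=1+n_1t^{-1}+\cdots$, and let $\langle\,,\,\rangle$ be the Killing form. Then $n\mapsto\langle e,n_1\rangle$ is a character of $\hG_1$. Define an $\bS$-invariant function $\mu$ on $Y$ by
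\[
\mu(nt^\epsilon):=\langle e,n_1\rangle\quad(v\text{ complex}),\qquad\mu(g):=\langle e,\pi(g)_1\rangle\quad(v\text{ real}).
\]
The group $L_0$ acts on $Y$, so $Y_\fb$ is defined for all $\fb\in\cB$ by translation. The function $\mu$ vanishes on $Y_\fb$ whenever $e\in\fb$. In particular it vanishes on $Y_{\fb^+}$.

\begin{lem}\label{lem:crit}
There is a proper $\TT$-equivariant map from $Y_{\fb^+}$ to a finite-dimensional vector space $C$ with an action of $\ad e$, such that:
\begin{enumerate}
\item $\bS$ has no zero weight on $C$;
\item the points of $Y_{\fb^+}$ that are stratified critical points of $\mu$ map to $C^e:=\ker(\ad e|_C)$;
\item $d_P(\chi_s)^{-1}\eu(C^e)^{-1}$ is entire.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C$ be spanned by the $e_\alpha t^{-m}$, where $\alpha$ is a root of $\fb^+$, $m$ is less than a large constant, and
\[
m>\max(0,-\epsilon_\alpha)\quad(v\text{ complex}),\qquad m>0,\ m\not\equiv\epsilon_\alpha\bmod2\quad(v\text{ real}).
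\]
The map is $\exp(c)t^\epsilon\mapsto c$ in the complex case and $g\mapsto\log\pi(g)$ in the real case. For fixed $\alpha$ the weights of these vectors vanish at distinct poles of $L(1,\nu_\alpha)$. If $\alpha$ is a root of $\fm\cap\fb^+$, the weights restrict to positive constants. This proves (1) and (3).

At a stratified critical point $y$, the differential $d\mu$ is the pullback of a vector conormal to the $\hG[[t]]$-orbit of $q(y)$. Such a vector has the form $X\mapsto\operatorname{Res}\langle\eta,X\rangle dt$ with $\eta\in\fg[[t]]$. Evaluating it on $\operatorname{Lie}\hG_1$ shows that $\eta=e$ in the complex case and $\eta=-2e$ in the real case.

In the complex case $\eta$ also annihilates the Lie algebra of the stabilizer of $y$, so it belongs to that Lie algebra. Thus $\exp(\CC e)$ fixes $y$, which gives (2). In the real case $\pi$ is invariant under right translation by $\hG((t^2))$. If $g$ represents $y$, it follows that $\Ad(g^{-1})e$ is orthogonal to $\fg((t^2))$, and so is even in $t$. Hence $\pi(g)$ centralizes $e$, which gives (2).
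\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local} for Archimedean $v$]
Translating $g$ on the left by an element of $B(F_v)$ multiplies $(\varphi_w)$ by a tautological class. By the Iwasawa decomposition we may therefore take $g=1$. By linearity we may assume that the section $f'$ of \eqref{lift} has the form \eqref{Ktype}. Let $\zeta:=\iota_{w_M}(\xi)\in H_{w_M}$, and let $u_w\in H'_w$ be the linear form $u\circ\iota_w^{-1}$. By Proposition \ref{prop:model}, up to a constant independent of $w\in\Omega$,
\begin{equation}\label{pair}
N_w(\nu_s)f_s(1)=\int\zeta\cap u_w.
\end{equation}
The integrand is a Borel--Moore class on $Y_{\fb^+}\cap Y_{\fb_w}$. The integral can be computed by pushing forward to $C$, so its restriction to $\bS$ is defined by Lemma \ref{lem:crit}(1).

The set $Y_{\fb_{w_1}}$ is stable under the Borel subgroup of $L_0$ that fixes $\fb_{w_1}$. Hence $u_{w_1}$ extends to an $(L_0\times\CC^\times)$-equivariant class $\widetilde u$ on $\cB\times Y$, with coefficients in $\CC\boxtimes D\cK$ and supports in $\{(\fb,y):y\in Y_\fb\}$. Its restriction over $\fb_w$ is $u_w$. Restrict $\widetilde u$ to $\cB_e\times Y$ and to the torus $\bS$. It is then supported in $\cB_e\times Y_0$, where $i:Y_0\hookrightarrow Y$ is the zero locus of $\mu$. So we may regard it as having coefficients in $\CC\boxtimes D(i^*\cK)$.

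The canonical map $i^!\cK\to i^*\cK$ factors through the complex of vanishing cycles
\[
\phi:=i^*R\Gamma_{\{\re\mu\geq0\}}\cK,
\]
which is supported on the stratified critical locus of $\mu$ \cite[Chapter VIII]{KS}. Let $Y^c$ be the intersection of this locus with $Y_{\fb^+}$. Since $Y_{\fb^+}\subset Y_0$, we have maps
\[
H^*_{\bS,Y_{\fb^+}}(Y,\cK)\lto H^*_{\bS,Y_{\fb^+}}(Y_0,\phi)=H^*_{\bS,Y^c}(Y_0,\phi)\lto H^*_{\bS,Y^c}(Y_0,i^*\cK).
\]
Let $\zeta'$ be the image of $\zeta$. The classes $\zeta'$ and $i^*\zeta$ agree once supports are enlarged to $Y_{\fb^+}$. So we may replace $\zeta$ by $\zeta'$ in \eqref{pair}.

By Lemma \ref{lem:crit}(2), we can push $\zeta'\cap\widetilde u$ forward to $\cB_e\times C^e$. The result has the form $c\boxtimes[C^e]$ with $c\in H^*_\bS(\cB_e)$. Thus
\[
\int\zeta\cap u_w=\frac{c_w}{\eu(C^e)}\qquad(w\in\Omega).
\]
The element of $\operatorname{Lie}\bS$ corresponding to $s=s_0$ acts trivially on $\cB$. So the expansion of $c$ at $s_0$ lies in $H^*_{A^\vee}(\cB_e)\otimes\CC[[z]]$. The theorem now follows from Lemma \ref{lem:S} and Lemma \ref{lem:crit}(3).
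\end{proof}

\section{Schwartz spaces}\label{sec:Schwartz}

Let $P$ be maximal for one more moment, and let $w^M$ be the longest element of $W^M$. The $L$-factors in the definition of $N_{w^M}$ telescope, and we obtain
\begin{equation}\label{FN}
\frac{\cF_{Q|P}(\chi_s)f(g)}{d_Q(\chi_s)}=\varepsilon(s)\,\frac{N_{w^M}(\nu_s)f(\dot w^Mg)}{d_P(\chi_s)}.
\end{equation}
Here $\varepsilon(s)$ is a ratio of $\varepsilon$-factors. From now on $M$ is arbitrary unless we say otherwise.

\begin{lem}\label{lem:hol}
The operator $\cF_{Q|P}(\chi)\prod_{\beta\in\Sigma_Q-\Sigma_P}d_\beta(\chi)^{-1}$ is entire. Suppose that $v$ is Archimedean and that $\re\chi$ lies in a compact set on which $\Sigma_Q-\Sigma_P$ is nonnegative. Then the norm of $\cF_{Q|P}(\chi)$ on a $K_v$-isotypic component is bounded by a polynomial in $\chi$ and the highest weight.
\end{lem}

\begin{proof}
Factor the operator along a minimal gallery. Each factor is induced from a Levi subgroup in which $M$ is maximal, so we may assume that $P$ is maximal. The first assertion then follows from \eqref{FN} and Theorem \ref{thm:local}, since the components of a class are power series. The bound follows from \eqref{rank1} and Stirling's formula away from the poles of the individual factors. There are boundedly many such poles in a vertical strip, and near them we apply the maximum principle.
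\end{proof}

For a function $f$ on $X_P^\circ(F_v)$ the Mellin transform is
\[
f_\chi(x):=\int_{A(F_v)}\delta_P^{-1/2}(a)\chi^{-1}(a)f(ax)\,da\in I_P(\chi).
\]
If $f\in\cS(X_P^\circ(F_v))$, we define $\cF_{Q|P}f$ by applying Mellin inversion over unitary $\chi$ to $\cF_{Q|P}(\chi)f_\chi$. We then define $\cS(X_P(F_v))$ by \eqref{S:def}. By \eqref{F:cocycle} the same rule gives $G(F_v)$-equivariant isomorphisms
\[
\cF_{Q|P}:\cS(X_P(F_v))\lto\cS(X_Q(F_v)),\qquad\cF_{R|Q}\cF_{Q|P}=\cF_{R|P}.
\]
By Lemma \ref{lem:hol}, the Mellin transform of $f\in\cS(X_P(F_v))$ is holomorphic for $\re\chi$ in the chamber of $P$. Shifting contours, we obtain for every $\sigma$ in that chamber
\begin{equation}\label{bound}
|f(ak)|\ll_{f,\sigma}\delta_P^{1/2}(a)|a|^\sigma\qquad(a\in A(F_v),\ k\in K_v).
\end{equation}

Let $v$ be finite with $\psi_v$ unramified. The \textbf{basic function} $b_P$ is the $K_v$-invariant function with $(b_P)_\chi(1)=d_P(\chi)$ for unramified $\chi$. By the Gindikin--Karpelevich formula, $\cF_{Q|P}(\chi)$ sends $(b_P)_\chi$ to $(b_Q)_\chi$. The Laurent polynomials $d_R^{-1}$ with $R\in\cP(M)$ have no common zero, because $d_R$ has no pole over the chamber of $R$. By the Nullstellensatz $b_P\in\cS(X_P(F_v))$; this argument is from \cite{BK99}. We form $\cS(X_P(\A_F))$ as the restricted tensor product with respect to the $b_P$.

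For $f\in\cS(X_P(\A_F))$ and $Q\in\cP(M)$ write
\[
f_Q:=\cF_{Q|P}f,\qquad\theta_Q(f):=\sum_{x\in X_Q^\circ(F)}f_Q(x).
\]
By \eqref{bound} and the convergence of the Euler product $d_Q$, the sum of the absolute values is dominated by an Eisenstein series at any parameter deep in the chamber of $Q$. So it converges by Godement's criterion. The same estimate shows that $\theta_Q(\cF_{P|R}\phi\otimes f^v)$ is continuous in $\phi\in\cS(X_R^\circ(F_v))$ for Archimedean $v$.

Now let $P'$ be a parabolic subgroup with Levi factor $M'\geq M$, and put $L:=M'^{\der}$. This group is again simply connected. For $Q\leq P'$ the fibers of $X_Q^\circ\to X_{P'}^\circ$ are copies of $X^\circ_{Q\cap L}$. For a function $f$ on $X_Q^\circ$ and $g\in G$, let $f^g(l):=f(lg)$ be its restriction to a fiber.

\begin{lem}\label{lem:fiber}
Let $Q,Q'\leq P'$ and $g\in G(F_v)$.
\begin{enumerate}
\item If $\phi\in\cS(X_R^\circ(F_v))$ then $(\cF_{R_{P'}|R}\phi)^g\in\cS(X^\circ_{R\cap L}(F_v))$. If $v$ is finite, $\cF_{R_{P'}|R}\phi$ has bounded support, and it has compact support over each compact subset of $X^\circ_{P'}(F_v)$.
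\item If $f\in\cS(X_Q(F_v))$ then $f^g\in\cS(X_{Q\cap L}(F_v))$ and $(\cF_{Q'|Q}f)^g=\cF_{Q'\cap L|Q\cap L}(f^g)$.
\item If $g\in K_v$ then $b_Q^g=b_{Q\cap L}$.
\end{enumerate}
\end{lem}

\begin{proof}
Every $\beta\in\Sigma_{R_{P'}}-\Sigma_R$ comes from $N_{P'}$. So there is a character $\sigma'$ of $M'$ that is positive on all of them. By Lemma \ref{lem:hol}, for any $\sigma$ the bound \eqref{bound} holds for $\cF_{R_{P'}|R}\phi$ and its derivatives with exponent $\sigma+n\sigma'$, once $n$ is large. As $\sigma'$ is trivial on $L$, this proves (1) for Archimedean $v$.

For finite $v$, the Mellin transform is a rational function whose denominator is a product of the $d_\beta^{-1}$ for these $\beta$. Its expansion has only finitely many terms below any given degree with respect to $\sigma'$. This proves (1). The same expansion of $d_Q$ proves (3).

The operator $\cF_{Q'|Q}(\chi)$ is induced from the corresponding operator for $L$. Mellin inversion in the remaining variables gives the identity in (2). The first assertion of (2) follows from this identity and (1).
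\end{proof}

\section{Poles of Eisenstein series}\label{sec:poles}

In this section $P$ is maximal and $Q$ is its opposite.

\begin{proof}[Proof of Theorem \ref{thm:poles}]
We may assume that $f$ is a pure tensor. By \eqref{FE} the constant term of $E(g,f_{\chi_s})$ along $U$ is
\begin{equation}\label{CT}
E_U(g,f_{\chi_s})=\sum_{w\in W^M}a_w(s)\prod_v\varphi_{w,v},
\end{equation}
where $\varphi_{w,v}$ is attached to $(f_v)_{\chi_s}$ and $g_v$ by \eqref{phi}. Almost all the $\varphi_{w,v}$ equal $1$. The Eisenstein series is concentrated on the Borel subgroup, so it has the same poles as \eqref{CT}. Fix $s_0$, and break the sum into the sets $\Omega=w_1W_0\cap W^M$.

We may apply Theorem \ref{thm:local} to $Q$, with the Borel subgroup $(B\cap M)N_Q$. This involves the same $\nu_s$, the same $e$ and the same varieties; only the sign of $\re s_0$ is reversed. By \eqref{FN} and (N1), the family attached to $\cF_{Q|P}f_v$ is a unit times the family attached to $f_v$. The section $(f_v)_{\chi_s}$ is holomorphic for $\re s\geq0$, and $(\cF_{Q|P}f_v)_{\chi_s}$ is holomorphic for $\re s\leq0$. So $(\varphi_{w,v})_{w\in\Omega}$ is a class for every $v$ and every $s_0$.

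By Proposition \ref{prop:global} and \eqref{loc}, the sum over $\Omega$ has a pole of order at most $m(\chi,s_0)$. This number is zero if $\re s_0=0$. If $f_v\in C_c^\infty(X_P^\circ(F_v))$ at a finite place and $\re s_0<0$, then $(\varphi_{w,v})$ is a compact class. In that case the sum over $\Omega$ is regular by \eqref{loc}.
\end{proof}

Normalize the idele class characters $\chi$ to be trivial on the diagonal copy of $\RR_{>0}$. Its Lie algebra acts on Schwartz functions by an operator $\partial$ with $(\partial f)_{\chi_s}=sf_{\chi_s}$.

\begin{prop}\label{prop:shift}
Let $\cS'$ be one of the spaces $\cS(X_P(\A_F))$, $\cS^{v,P}$, or $\cS^{v,P}\cap\cS^{v',Q}$, where $v\neq v'$ are finite. Let $p(s)$ be, respectively,
\[
\prod_{(k,j)\in\Lambda}(k^2s^2-(j+1)^2),\qquad\prod_{(k,j)\in\Lambda}(ks-j-1),\qquad1.
\]
Then $\theta_P(p(\partial)f)=\theta_Q(p(\partial)f)$ for all $f\in\cS'$.
\end{prop}

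\begin{proof}
By continuity we may assume that $f$ is $K$-finite. Let $\Delta(g)$ be the difference of the two sides for the right translate of $f$ by $g$. By Mellin inversion, $\Delta(g)$ is a constant times
\[
\sum_\chi\Big(\int_{\re s=\sigma}p(s)E(g,f_{\chi_s})\,ds-\int_{\re s=-\sigma}p(s)E(g,(f_Q)_{\chi_s})\,ds\Big)
\]
for large $\sigma$, and this expression converges absolutely. So $\Delta$ is a function of moderate growth on $G(F)\backslash G(\A_F)$. Its cuspidal components along all standard parabolic subgroups other than $B$ vanish. By \cite[\S I.3]{MW} it suffices to show that its constant term along $U$ vanishes.

The product over all places of the factors in \eqref{F:def} is $1$, so the global $\cF_{Q|P}(\chi_s)$ is the usual intertwining operator. Hence the two Eisenstein series have the same constant term \eqref{CT}. By Theorem \ref{thm:poles}, applied to $P$ and to $Q$, the product of \eqref{CT} with $p(s)$ is entire.

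By Lemma \ref{lem:tele}, each summand of \eqref{CT} is a product of partial Hecke $L$-functions and finitely many local factors. The $L$-functions grow polynomially in vertical strips. The Archimedean factors decrease rapidly, and the others are rational in $q_v^{-s}$. We can therefore shift the contour from $\sigma$ to $-\sigma$, along horizontal segments that stay a fixed distance from the poles of these rational functions.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We return to arbitrary $M$. We identify the spaces $\cS(X_P(\A_F))$ for $P\in\cP(M)$ by the Fourier transforms, and call the resulting space $\cS$.

\begin{prop}\label{prop:two}
If $v\neq v'$ are finite and $f\in\cS^{v,R}\cap\cS^{v',R'}$, then $\theta_R(f)=\theta_{R'}(f)$.
\end{prop}

\begin{proof}
Let $Q,Q'$ be consecutive members of a minimal gallery from $R$ to $R'$. Let $P'$ be the parabolic subgroup that they generate, and define $L$ as in \S\ref{sec:Schwartz}. Then $Q\cap L$ and $Q'\cap L$ are opposite maximal parabolic subgroups of $L$. By minimality $Q=R_{P'}$ and $Q'=R'_{P'}$.

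Let $g\in G(F)$. By Lemma \ref{lem:fiber}, $f_Q^g$ is an adelic Schwartz function for $L$ with Fourier transform $f_{Q'}^g$. The first is compactly supported at $v$ and the second at $v'$. By Proposition \ref{prop:shift} they have the same sum over rational points. Summing over $g\in P'^{\der}(F)\backslash G(F)$ gives $\theta_Q(f)=\theta_{Q'}(f)$.
\end{proof}

We now recover the boundary terms by decomposing the test function at an auxiliary place. A device of this kind was used by Lafforgue for reductive monoids \cite{La}.

\begin{lem}\label{lem:Theta}
There is a unique linear form $\Theta$ on $\cS$ that agrees with $\theta_R$ on $\cS^{v,R}$ for all $R$ and all finite $v$. It is $G(F)$-invariant.
\end{lem}

\begin{proof}
Fix finite places $v\neq v'$. Split the local Schwartz space at $v'$ as a direct sum of subspaces of the summands in \eqref{S:def}. This gives projections $\mathrm{pr}_{R'}:\cS\to\cS^{v',R'}$ that sum to the identity and preserve each $\cS^{v,R}$. Write $f=\sum_Rf^{(R)}$ with $f^{(R)}\in\cS^{v,R}$. By Proposition \ref{prop:two},
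\[
\sum_R\theta_R(f^{(R)})=\sum_{R,R'}\theta_{R'}(\mathrm{pr}_{R'}f^{(R)})=\sum_{R'}\theta_{R'}(\mathrm{pr}_{R'}f).
\]
So the left side depends neither on the decomposition nor on $v$. We take it as the definition of $\Theta(f)$. Uniqueness is clear, and it implies invariance.
\end{proof}

Fix $P$. For $P'\geq P$ let $\Theta^L$ be the form of Lemma \ref{lem:Theta} for the group $L=M'^{\der}$, and put
\[
\Theta_{P'}(f):=\sum_{g\in P'^{\der}(F)\backslash G(F)}\Theta^L(f_P^g).
\]
If $f\in\cS^{v,R}$, then by Lemma \ref{lem:fiber} the term $\Theta^L(f_P^g)$ is the sum of $f_{R_{P'}}$ over the rational points of a fiber. Hence the series converges absolutely, and
\begin{equation}\label{ThetaP}
\Theta_{P'}(f)=\theta_{R_{P'}}(f)\qquad(f\in\cS^{v,R}).
\end{equation}
At the vertex $0\in X_P(F)$, which is the stratum $X_G^\circ$, define
\begin{equation}\label{ev0}
\ev_0(f):=\sum_{P\leq P''\leq G}(-1)^{r(G)-r(P'')}\Theta_{P''}(f).
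\end{equation}
This form is $G(F)$-invariant. For $x=P'^{\der}g\in X_{P'}^\circ(F)$ define $\ev_x(f):=\ev_0^L(f_P^g)$, where $\ev_0^L$ is \eqref{ev0} for $L$. By invariance this does not depend on the choice of $g\in G(F)$.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:explicit}]
Assertion (1) of Theorem \ref{thm:main} is clear. By \eqref{ThetaP} and the definitions,
\[
\sum_{x\in X_{P'}^\circ(F)}\ev_x(f)=\sum_{P\leq P''\leq P'}(-1)^{r(P')-r(P'')}\Theta_{P''}(f),
\]
with absolute convergence. This is the first formula of Theorem \ref{thm:explicit}. Summing over $P'$, we find that $\sum_{x\in X_P(F)}\ev_x(f)=\Theta(f)$. The right side does not depend on $P$, and this proves (3).

We turn to (2). The closure in $X_P$ of the fiber over $x$ is $X_{P\cap L}$, and $x$ is its vertex. So it suffices to treat $x=0$. Let $P_1,\dots,P_n$ be the maximal parabolic subgroups containing $P$. The vertex is the common zero of the Pl\"ucker maps $\mathrm{Pl}_i:X_P\to X_{P_i}$. Let $\tau_i$ be the characteristic function of $\{|\mathrm{Pl}_i|_v\geq c\}$, for some $c>0$ and some norm.

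We claim that $\tau_i\cS\leq\sum_{R\leq P_i}\cS^{v,R}$. Indeed, let $f\in\cS^{v,R}$ and put $R':=R_{P_i}$. By Lemma \ref{lem:fiber}(1), $\tau_if_{R'}$ is compactly supported at $v$. The function $\tau_i$ is constant on the fibers over $X_{P_i}^\circ$, so $\cF_{P|R'}(\tau_if_{R'})=\tau_if_P$ by Lemma \ref{lem:fiber}(2). This proves the claim.

If $f_v$ vanishes near $0$, then for small $c$ we have $f=\sum_i\tau_i\prod_{j<i}(1-\tau_j)f$. By the claim we may therefore assume that $f\in\cS^{v,R}$ with $R\leq P_i$. In this case $R_{P''}=R_{P''\cap P_i}$ for every $P''\geq P$. By \eqref{ThetaP} the terms of \eqref{ev0} cancel in pairs. This proves (2).

Finally, let $(\ev_x)$ be any family as in Theorem \ref{thm:main}, and let $f\in\cS^{v,R}$. By (1) and (2), the right side of \eqref{PS} with $Q=R$ is $\theta_R(f)$. This completes the proof of Theorem \ref{thm:explicit}.
\end{proof}

\section{Application to summation over points on a cone}\label{sec:app}

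Let $F=\QQ$ and let $P$ be maximal, so that $X_P$ is a cone in a fundamental representation. Write $\delta_P=|\omega|^{2r}$. The following extends the asymptotic expansion for split quadrics in \cite{Getz} to all such cones.

\begin{cor}\label{cor:count}
Let $f=f_\infty\otimes f^\infty\in\cS(X_P(\A_\QQ))$. There are polynomials $c_{s_0}$ such that, for every $N$, as $H\to\infty$ one has
\[
\sum_{x\in X_P^\circ(\QQ)}f_\infty\Big(\frac xH\Big)f^\infty(x)=\sum_{s_0}H^{r+s_0}c_{s_0}(\log H)+O_{f,N}(H^{-N}).
\]
Here $s_0$ runs over the numbers $\pm(j+1)/k$ with $(k,j)\in\Lambda$, and the degree of $c_{s_0}$ is less than the number of pairs giving $s_0$. If $f\in\cS^{\ell,P}$ for some prime $\ell$, then only positive $s_0$ occur.
\end{cor}

\begin{proof}
Put $f_H(x):=H^{-r}f_\infty(x/H)f^\infty(x)$, so that $H\frac{d}{dH}f_H=\partial f_H$. By Proposition \ref{prop:shift}, the function $\theta_P(f_H)-\theta_Q(f_H)$ is annihilated by $p(H\frac d{dH})$. So it is a combination of the functions $H^{s_0}\log^aH$ allowed in the statement. By \eqref{bound} for $Q$, one has $\theta_Q(f_H)=O(H^{-N})$ for every $N$.
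\end{proof}

The weight $f_\infty$ may be any smooth compactly supported function on $X_P^\circ(\RR)$. The function $f^\infty$ may impose arbitrary congruence conditions at finitely many primes, and at the other primes it is the basic function. Requiring that $x$ be primitive at a single prime $\ell$ puts $f$ in $\cS^{\ell,P}$.

For a split quadric in $2n$ variables, $r=n-1$ and $\Lambda=\{(1,n-2),(1,0)\}$. The terms with $s_0>0$ then have size $H^{2n-2}$ and $H^n$, in agreement with \cite{Getz}. For the closure of the minimal nilpotent orbit of $E_8$, one has $r=29/2$ and
\[
\Lambda=\{(1,27/2),\ (1,17/2),\ (1,9/2),\ (2,0)\}.
\]
So for $f\in\cS^{\ell,P}$ the weighted count of points on this cone is
\[
c_1H^{29}+c_2H^{24}+c_3H^{20}+c_4H^{15}+O(H^{-N})
\]
for constants $c_i$ depending on $f$.

\end{document}
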